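\documentclass[a4paper,11pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Hyp}{\mathbb{H}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\supp}{supp}
\def\half#1{\lfloor #1/2\rfloor}

\title[The dimension threshold for critical exponents]
      {The dimension threshold for critical exponents\\ of Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  The critical exponent of a discrete group of isometries of
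  hyperbolic $n$-space is at most~$n-1$. We prove that torsion-free
  discrete groups of rational homological dimension at most~$d$ come
  arbitrarily close to this bound if and only if~$d \geq \half n$. At
  the threshold, we construct convex cocompact examples. Their limit
  sets have rational cohomological dimension~$\half n - 1$ and
  Hausdorff dimension tending to~$n-1$.
\end{abstract}

\maketitle

\section{Introduction}

The size of a Kleinian group can be measured algebraically, by its
homological dimension, and geometrically, by the growth of its orbits.
Large dimension forces fast growth. For example, a torsion-free convex
cocompact group~$\Gamma$ has critical
exponent~$\delta(\Gamma) \geq \hd_\Q \Gamma - 1$~\cite{kapovich}.

We are interested in the converse. The critical exponent of a discrete
subgroup of~$\Isom(\Hyp^n)$ is at most~$n-1$, and this value is
attained by lattices. In dimensions $2$ and~$3$, it can be approached
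by Schottky groups, which have dimension~$1$.

\begin{question}[gap problem for critical exponents]\label{q:gap}
  For which $n$ and~$d$ are there torsion-free discrete
  subgroups~$\Gamma \subset \Isom(\Hyp^n)$ with~$\hd_\Q \Gamma \leq d$
  and with $\delta(\Gamma)$ arbitrarily close to~$n-1$\,?
\end{question}

We answer this question for all $n$ and~$d$. A group is
\emph{virtually compact special} if some finite index subgroup is the
fundamental group of a compact special cube complex. For
every~$n \geq 2$, the group~$\Isom(\Hyp^n)$ contains cocompact lattices
with this property, for instance the cocompact arithmetic lattices of
simplest type~\cite{bhw}.

\begin{thm}\label{thm:main}
  Let $n \geq 2$. Then the following hold:
  \begin{enumerate}
  \item Every virtually compact special cocompact lattice
    in~$\Isom(\Hyp^n)$ contains a sequence~$(\Gamma_i)_{i \in \N}$ of
    torsion-free convex cocompact subgroups with
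    \[ \cd_\Q \Gamma_i = \hd_\Q \Gamma_i = \half n
       \quad\text{and}\quad
       \lim_{i \rightarrow \infty} \delta(\Gamma_i) = n-1.
    \]
  \item There is an~$\varepsilon_n > 0$ such that every torsion-free
    discrete subgroup~$\Gamma$ of~$\Isom(\Hyp^n)$
    with~$\hd_\Q \Gamma < \half n$ satisfies
    \[ \delta(\Gamma) \leq n - 1 - \varepsilon_n.
    \]
  \end{enumerate}
  In particular, the groups in Question~\ref{q:gap} exist if and only
  if~$d \geq \half n$.
\end{thm}

Gaps for \emph{classical} Schottky groups were found by Phillips and
Sarnak for~$n \geq 4$~\cite{phillipssarnak} and by Doyle
for~$n = 3$~\cite{doyle}. The closest earlier work is due to
Bowen~\cite{bowen}, who linked the problem to $L^2$-Betti numbers. For
even~$n \geq 4$, he obtained a gap for residually finite groups whose
middle Betti numbers vanish asymptotically, in particular for free
groups. His method uses $L^2$-harmonic forms on~$\Hyp^n$, which do not
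exist for odd~$n$. The first part of Theorem~\ref{thm:main} shows that
the $L^2$-obstruction stops exactly where the gap does.

Our construction only controls dimensions over~$\Q$. We do not know
the answer to the integral version:

\begin{question}
  Can the groups in Theorem~\ref{thm:main}~(1) be chosen
  with~$\cd_\Z \Gamma_i = \half n$?
\end{question}

\subsection*{Applications}

For convex cocompact groups, Theorem~\ref{thm:main} compares two
notions of dimension of the limit set. We write $\dim_\Q$ for the
cohomological dimension of a compact metric space with rational
coefficients.

\begin{cor}[limit sets]\label{cor:limitsets}
  Let $n \geq 2$ and~$d \in \N$. Then the following are equivalent:
  \begin{enumerate}
  \item There are convex cocompact subgroups of~$\Isom(\Hyp^n)$ whose
    limit sets satisfy~$\dim_\Q \leq d$ and have Hausdorff dimension
    arbitrarily close to~$n-1$.
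  \item We have~$d \geq \half n - 1$.
  \end{enumerate}
\end{cor}
\begin{proof}
  By Selberg's lemma, it suffices to consider torsion-free infinite
  groups~$\Gamma$. The limit set of~$\Gamma$ has Hausdorff
  dimension~$\delta(\Gamma)$~\cite{sullivandensity}, and its rational
  cohomological dimension is~$\cd_\Q \Gamma - 1$~\cite{bestvinamess}.
  Now apply Theorem~\ref{thm:main}.
\end{proof}

For example, $S^3$ and~$S^4$ contain such limit sets
with~$\dim_\Q = 1$ whose Hausdorff codimension is arbitrarily small,
whereas $S^5$ does not.

The threshold is additive under products. Here, the critical exponent
is replaced by the bottom~$\lambda_0$ of the $L^2$-spectrum of the
Laplacian.

\begin{cor}[products]\label{cor:products}
  Let $n_1, \dots, n_r \geq 2$, let
  $X := \Hyp^{n_1} \times \dots \times \Hyp^{n_r}$, and let~$d \in \N$.
  The infimum of~$\lambda_0(\Gamma\backslash X)$ over all torsion-free
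  discrete subgroups~$\Gamma$ of~$\prod_i \Isom(\Hyp^{n_i})$
  with~$\hd_\Q \Gamma \leq d$ is zero if and only
  if~$d \geq \sum_i \half{n_i}$.
\end{cor}

This corollary is proved together with Theorem~\ref{thm:main} in
Section~\ref{subsec:proofmain}.

\subsection*{Strategy of proof}

A critical exponent close to~$n-1$ means that the quotient manifold
contains a large region with small boundary. We measure this by the
\emph{defect} of a local isometry of finite cube complexes: the
proportion of vertices at which an edge is missing
(Definition~\ref{def:defect}). The examples come from the following
result:

\begin{thm}\label{thm:cubical}
  Let $n \geq 2$ and let $C_0$ be a compact connected special cube
  complex whose fundamental group is a cocompact lattice
  in~$\Isom(\Hyp^n)$. For every~$\varepsilon > 0$ there is a compact
  connected cube complex~$C$ with a local
  isometry~$C \longrightarrow C_0$ such that
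  \[ \df(C) \leq \varepsilon
     \quad\text{and}\quad
     \hd_\Q \pi_1(C) \leq \half n.
  \]
\end{thm}

If the top $L^2$-Betti number of a group vanishes, then one can often
lower the dimension by one by passing to a normal subgroup with
amenable quotient. This principle is due to Kielak and
Linton~\cite{kielaklinton}, Fisher~\cite{fisher}, and Fisher and
Klinge~\cite{fisherklinge}. Their arguments start from a group of
finite type, and the normal subgroup need not be finitely generated.
So the step cannot simply be repeated. We show that in the
special setting the normal subgroup contains \emph{convex cocompact}
subgroups of arbitrarily small additional defect. They are obtained by
repeatedly cutting out large boxes from abelian coverings. Convex
cocompact groups have no $L^2$-homology above the middle dimension,
and so the process continues down to dimension~$\half n$.

For the gap, we let an auxiliary group~$H$ act on the
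space~$G/\Gamma$, whose volume may be infinite:

\begin{thm}\label{thm:expansion}
  Let $G$ be a unimodular Lie group with finitely many components, let
  $k \geq 1$, and let $H \subset G$ be a discrete subgroup that has a
  finite classifying space and satisfies~$b_k^{(2)}(H) > 0$. Then there
  exist a finite set~$S \subset H$ and a~$\beta > 0$ such that
  \[ \nu(S \cdot A \setminus A) \geq \beta \cdot \nu(A)
  \]
  holds for all discrete subgroups~$\Gamma \subset G$
  with~$\hd_\Q \Gamma < k$ and all compact
  sets~$A \subset G/\Gamma$. Here, $\nu$ is a $G$-invariant Radon
  measure on~$G/\Gamma$.
\end{thm}

This is a variant, for infinite measures, of Gaboriau's observation
that $L^2$-Betti numbers obstruct measurable embeddings into groups of
small dimension~\cite{gaboriau}. For Theorem~\ref{thm:main}, we take
$H$ to be a cocompact lattice of a totally geodesic
subspace~$\Hyp^{2\half n} \subset \Hyp^n$.

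\subsection*{Organisation of this article}

Section~\ref{sec:kleinian} collects the facts on $L^2$-Betti numbers
and Kleinian groups that we need. The box construction for special
cube complexes is developed in Section~\ref{sec:cubes}.
Section~\ref{sec:proofs} contains the proofs of
Theorems~\ref{thm:cubical}, \ref{thm:expansion}, and~\ref{thm:main}.

\section{Kleinian groups}\label{sec:kleinian}

\subsection{Dimensions and $L^2$-Betti numbers}

The \emph{rational homological dimension}~$\hd_\Q \Gamma$ of a
group~$\Gamma$ is the supremum of all~$k$ such
that~$H_k(\Gamma;V) \neq 0$ for some $\Q\Gamma$-module~$V$. It does not
increase when passing to subgroups.

Suppose that $\Gamma$ has a finite classifying space with $n_k$~cells
in dimension~$k$. Then~$\hd_\Q \Gamma = \cd_\Q \Gamma$. The boundary
operators~$\partial_k$ of the universal covering are matrices
over~$\Z\Gamma$, and
\begin{equation}\label{eq:betti}
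  b_k^{(2)}(\Gamma)
  = n_k - \rk^{(2)} \partial_k - \rk^{(2)} \partial_{k+1},
\end{equation}
where $\rk^{(2)}$ denotes the von Neumann rank~\cite{lueck}. We will
use two standard properties of this rank:
\begin{itemize}
\item Let $(\Gamma_j)_j$ be a descending chain of normal subgroups
  of~$\Gamma$ with trivial intersection and amenable quotients. Then
  the von Neumann rank of a matrix over~$\Q\Gamma$ is the limit of the
  von Neumann ranks of its images
  over~$\Q[\Gamma/\Gamma_j]$~\cite{schickapprox}\cite[Chapter~13]{lueck}.
\item If $Q$ is a torsion-free nilpotent group, then $\Q Q$ is an Ore
  domain, and the von Neumann rank of a matrix over~$\Q Q$ is its rank
  over the Ore field of fractions~\cite[Chapter~10]{lueck}. Hence, it
  is also the rank over any division ring containing~$\Q Q$.
\end{itemize}

By a result of Dodziuk~\cite{dodziuk}, $\Hyp^n$ carries a non-zero
$L^2$-harmonic $k$-form if and only if~$2k = n$. In particular, the
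fundamental group~$H$ of a closed hyperbolic $2q$-manifold
satisfies~$b_q^{(2)}(H) > 0$.

\subsection{Critical exponents}

The \emph{critical exponent}~$\delta(\Gamma)$ of a discrete
subgroup~$\Gamma \subset \Isom(\Hyp^n)$ is the abscissa of convergence
of the series~$\sum_{\gamma \in \Gamma} e^{-s \cdot d(x,\gamma x)}$.
For a complete Riemannian manifold~$M$, the number~$\lambda_0(M)$ is the
infimum of~$\|\nabla f\|_2^2/\|f\|_2^2$ over all non-zero compactly
supported smooth functions~$f$ on~$M$. If $\Gamma$ is torsion-free,
then the formula of Elstrodt, Patterson, and
Sullivan~\cite{sullivanpositivity} states that
\begin{equation}\label{eq:eps}
  \lambda_0(\Gamma \backslash \Hyp^n) =
  \begin{cases}
    \delta(\Gamma) \cdot \bigl(n-1-\delta(\Gamma)\bigr)
      & \text{if $\delta(\Gamma) \geq (n-1)/2$,}\\
    (n-1)^2/4 & \text{otherwise.}
  \end{cases}
\end{equation}
Thus, for fixed~$n \geq 2$, a sequence of critical exponents tends
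to~$n-1$ if and only if the corresponding values of~$\lambda_0$ tend
to~$0$.

\subsection{Convex cocompact groups}

A discrete subgroup of~$\Isom(\Hyp^n)$ is \emph{convex cocompact} if it
acts cocompactly on some non-empty closed convex invariant set.
Quasi-convex subgroups of cocompact lattices are convex cocompact.

\begin{prop}[vanishing above the middle dimension]\label{prop:vanishing}
  Let $\Gamma \subset \Isom(\Hyp^n)$ be torsion-free and convex
  cocompact, and let~$k > n/2$. Then~$b_k^{(2)}(\Gamma) = 0$.
\end{prop}
\begin{proof}
  The manifold~$M := \Gamma\backslash \Hyp^n$ is the interior of a
  compact manifold. Hence, we can choose compact smooth
  codimension~$0$ submanifolds~$M_0, M_1$ of~$M$ whose inclusions are
  homotopy equivalences and a closed convex $\Gamma$-invariant
  set~$U \subset \Hyp^n$ with
  \[ M_0 \subset \Gamma \backslash U \subset M_1^\circ.
  \]
  By the $L^2$-Hodge--de~Rham theorem for manifolds with
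  boundary~\cite{schickhodge}, the reduced $L^2$-de~Rham cohomology
  of~$\widetilde M_1$ in degree~$k$ has
  dimension~$b_k^{(2)}(\Gamma)$, its classes are represented by
  harmonic forms, and restriction to~$\widetilde M_0$ is an
  isomorphism. Let $\omega$ be such a harmonic form
  on~$\widetilde M_1$. We show that its restriction
  to~$\widetilde M_0$ represents zero.

  Let $P \subset U$ be compact with~$\Gamma \cdot P = U$ and let
  $a_\gamma := \sup_{\gamma P} |\omega|$. Interior elliptic estimates
  give~$\sum_{\gamma \in \Gamma} a_\gamma^2 < \infty$. The nearest
  point retraction~$\varrho \colon \Hyp^n \longrightarrow U$ is
  $1$-Lipschitz, and at distance~$t$ from~$U$ its differential has norm
  at most~$1/\cosh t$ almost everywhere~\cite{epsteinmarden}.
  The form~$\varrho^*\omega$ is closed in the weak sense, and it agrees
  with~$\omega$ almost everywhere on~$\widetilde M_0$.

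  For~$j \in \N$, the points of~$\varrho^{-1}(\gamma P)$ whose distance
  from~$U$ lies in~$[j,j+1]$ are contained in a ball of
  radius~$j + 1 + \operatorname{diam} P$. Therefore, there is a
  constant~$K$ with
  \[ \|\varrho^*\omega\|_2^2
     \leq K \cdot \sum_{\gamma \in \Gamma} a_\gamma^2
     \cdot \sum_{j \in \N} e^{(n-1-2k) \cdot j} < \infty.
  \]
  Because~$2k \neq n$, there are no non-zero $L^2$-harmonic $k$-forms
  on~$\Hyp^n$. By the Hodge--Kodaira decomposition, $\varrho^*\omega$
  is thus an $L^2$-limit of differentials of compactly supported smooth
  forms. Restricting to~$\widetilde M_0$ proves the claim.
\end{proof}

\section{Special cube complexes}\label{sec:cubes}

We fix a finite simplicial graph with vertex set~$\Sigma$. Let
$A_\Sigma$ be the associated right-angled Artin group: it is generated
by the \emph{letters} in~$\Sigma$, and adjacent letters commute. No
letter is adjacent to itself.

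\subsection{A filtration of right-angled Artin groups}

We use a quotient of the usual Magnus expansion of~$A_\Sigma$
(compare~\cite{duchampkrob}). It is chosen so that its coefficients
are compatible with hyperplanes.

\begin{defi}[reduced Magnus expansion]
  A word in the letters~$\Sigma$ is \emph{admissible} if no two
  consecutive letters are adjacent. Let $\mathcal A$ be the
  $\Q$-algebra of formal, possibly infinite, linear combinations of
  admissible words. The product of two words is their concatenation if
  this is admissible, and zero otherwise. Let
  $\mathfrak m^j \subset \mathcal A$ be the ideal of all series that
  only involve words of length at least~$j$.

  For adjacent letters~$u,v$, we
  have~$(1+u)(1+v) = 1+u+v = (1+v)(1+u)$. Hence,
  $v \longmapsto 1 + v$ defines a
  homomorphism~$\mu \colon A_\Sigma \longrightarrow \mathcal A^\times$.
  We write $\mu_w(g)$ for the coefficient of the word~$w$
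  in~$\mu(g)$. For~$j \geq 1$, we set
  \[ N_j := \mu^{-1}(1 + \mathfrak m^j).
  \]
\end{defi}

The $N_j$ form a descending chain of normal subgroups
with~$N_1 = A_\Sigma$, and the quotients~$A_\Sigma/N_j$ are
torsion-free nilpotent. If $w v$ is admissible and $u$ is a letter,
then
\begin{equation}\label{eq:coeff}
  \mu_{wv}(g \cdot u) - \mu_{wv}(g) =
  \begin{cases}
    \mu_w(g) & \text{if $u = v$,}\\
    0 & \text{otherwise.}
  \end{cases}
\end{equation}

\begin{prop}[Magnus order]\label{prop:order}
  We have~$\bigcap_{j \geq 1} N_j = \{1\}$. Moreover, $A_\Sigma$ has a
  bi-invariant total order in which every~$N_j$ is convex.
\end{prop}
\begin{proof}
  Let $g \neq 1$. We write~$g = v_1^{a_1} \cdots v_r^{a_r}$ with
  letters~$v_i$, non-zero exponents~$a_i$, and minimal~$r$. A
  \emph{chain} is a sequence~$i_1 < \dots < i_\ell$ of indices in which
  consecutive letters are distinct and non-adjacent. Choose a chain of
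  maximal length~$\ell$ and let~$w := v_{i_1} \cdots v_{i_\ell}$. No
  two consecutive letters of~$w$ are equal. Thus, $\mu_w(g)$ is the
  sum, over all chains that spell~$w$, of the products of the
  corresponding exponents.

  Suppose that a different chain~$i'_1 < \dots < i'_\ell$ also
  spells~$w$, say with~$i_t < i'_t$. By minimality of~$r$, there is an
  index~$p$ between $i_t$ and~$i'_t$ such that $v_p$ is neither equal
  nor adjacent to~$v_{i_t}$. Then
  $i_1, \dots, i_t, p, i'_t, \dots, i'_\ell$ is a longer chain, which
  is impossible. Hence,
  $\mu_w(g) = a_{i_1} \cdots a_{i_\ell} \neq 0$ and
  so~$g \notin N_{\ell+1}$.

  We order the admissible words first by length and then
  lexicographically, and we declare~$g \neq 1$ to be positive if the
  first non-zero coefficient of~$\mu(g) - 1$ is positive. On~$N_j$,
  the degree~$j$ part of~$\mu$ is additive and invariant under
  conjugation by~$A_\Sigma$. It follows that this defines a
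  bi-invariant total order, and that each~$N_j$ is convex.
\end{proof}

\subsection{Labelled cube complexes}

We refer to Haglund and Wise~\cite{haglundwise} for the following
facts. A compact special cube complex admits a combinatorial local
isometry to the Salvetti complex of a right-angled Artin group. A
local isometry between connected non-positively curved cube complexes
is $\pi_1$-injective, and it lifts to an embedding of universal
coverings with convex image.

\begin{defi}[labelled complex, depth]
  A \emph{labelled complex} is a compact connected cube complex~$C$
  together with a combinatorial local isometry to the Salvetti complex
  of~$A_\Sigma$. Its edges are then oriented and labelled by letters,
  and every edge path has a label in~$A_\Sigma$. We say that $C$ has
  \emph{depth~$j$} if the label of every closed edge path lies in~$N_j$.
  A \emph{wall} of~$C$ is a class of edges under the equivalence
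  relation generated by being opposite in a square.
\end{defi}

Every labelled complex has depth~$1$. Opposite edges of a square have
the same label and the same direction. Edges of a cube that point in
different coordinate directions have adjacent labels; in particular,
they belong to different walls.

\begin{defi}[defect]\label{def:defect}
  Let $C \longrightarrow C_0$ be a combinatorial local isometry between
  non-empty compact cube complexes. A vertex of~$C$ is
  \emph{deficient} if the induced map on its link is not surjective on
  vertices. The \emph{defect}~$\df(C)$ is the proportion of deficient
  vertices among all vertices of~$C$.
\end{defi}

\subsection{Boxes}

The next proposition increases the depth at an arbitrarily small cost
in defect, while keeping the complex compact.

\begin{prop}[box construction]\label{prop:box}
  Let $C_0$ be a labelled complex, let $C \longrightarrow C_0$ be a
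  local isometry from a compact connected cube complex, and suppose
  that $C$ has depth~$j$ with the induced labelling. Then for
  every~$\varepsilon > 0$ there is a compact connected cube
  complex~$C'$ with a local isometry~$C' \longrightarrow C$ such that
  $C'$ has depth~$j+1$ and
  \[ \df(C') \leq \df(C) + \varepsilon.
  \]
  Both defects are taken with respect to~$C_0$.
\end{prop}
\begin{proof}
  Let $\mathcal W$ be the finite set of walls of~$C$. Sending each
  positively oriented edge to the basis vector of its wall defines a
  $1$-cocycle with values in~$\Z^{\mathcal W}$. Let
  $\widehat C \longrightarrow C$ be the associated, possibly
  disconnected, covering; its vertex set
  is~$C^{(0)} \times \Z^{\mathcal W}$. For~$m \in \N$, let
  $B_m \subset \widehat C$ consist of all cubes whose vertices lie
  in~$C^{(0)} \times \{0,\dots,m\}^{\mathcal W}$.

  Suppose that some edges of~$B_m$ at a common vertex span a cube
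  of~$\widehat C$. These edges lie over pairwise different walls, and
  so they change pairwise different coordinates. Hence, the entire cube
  lies in~$B_m$. This shows that the links of~$B_m$ are full
  subcomplexes of the links of~$\widehat C$. Therefore,
  $B_m \longrightarrow C$ is a local isometry.

  A vertex~$(x,a)$ of~$B_m$ can only be deficient if $x$ is deficient
  or if some coordinate of~$a$ equals $0$ or~$m$. Consequently,
  \[ \df(B_m) \leq \df(C) + \frac{2 \cdot |\mathcal W|}{m+1}.
  \]
  We take~$m$ so large that the last term is at most~$\varepsilon$. The
  defect of~$B_m$ is a weighted average of the defects of its
  components. Thus, there is a component~$C'$ with the required bound.

  It remains to compute the depth. We fix a vertex of~$C$, and for each
  vertex~$x$ we let $g_x \in A_\Sigma$ be the label of a path from the
  fixed vertex to~$x$. As $C$ has depth~$j$, the class of~$\mu(g_x)$
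  modulo~$\mathfrak m^j$ does not depend on the path. Let $wv$ be an
  admissible word of length~$j$, where $v$ is a letter. For a
  positively oriented edge~$e$ with initial vertex~$x$, we set
  \[ c(e) :=
     \begin{cases}
       \mu_w(g_x) & \text{if $e$ is labelled by~$v$,}\\
       0 & \text{otherwise.}
     \end{cases}
  \]

  The function~$c$ is constant on walls. Indeed, the initial vertices
  of two opposite $v$-edges of a square are joined by an edge whose
  label~$u$ is adjacent to~$v$. Since $wv$ is admissible, $w$ does not
  end in~$u$. Hence, $\mu_w(g \cdot u) = \mu_w(g)$ for
  all~$g \in A_\Sigma$, by~\eqref{eq:coeff} (or trivially, if $w$ is
  empty).

  Now consider a closed edge path in~$C'$. Its image in~$C$ is a closed
  path, based at a vertex~$x$, with label~$h \in N_j$. This image
  crosses every wall algebraically zero times, and so the signed sum
  of~$c$ along it is zero. By~\eqref{eq:coeff}, this signed sum
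  equals~$\mu_{wv}(g_x \cdot h) - \mu_{wv}(g_x)$. As
  $\mu(h) \in 1 + \mathfrak m^j$, this difference is~$\mu_{wv}(h)$.
  Thus, all coefficients of~$\mu(h)$ in degree~$j$ vanish, which means
  that~$h \in N_{j+1}$.
\end{proof}

\section{Critical exponents of groups of small dimension}\label{sec:proofs}

We first construct the examples (Theorem~\ref{thm:cubical}), then prove
the expansion estimate (Theorem~\ref{thm:expansion}), and finally
translate both into statements on~$\lambda_0$.

\subsection{Lowering the dimension}

The following proposition is a version of the dimension drop of Fisher
and Klinge~\cite{fisherklinge}. We need it for the specific
chain~$(N_j)_j$ and therefore give a proof. The division ring in the
proof goes back to Eizenbud and Lichtman~\cite{eizenbudlichtman}.

\begin{prop}[dimension drop]\label{prop:drop}
  Let $\Gamma \subset A_\Sigma$ be a subgroup with a finite classifying
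  space and let~$c \geq 1$. If $\hd_\Q \Gamma \leq c$
  and~$b_c^{(2)}(\Gamma) = 0$, then there is a~$j \geq 1$ with
  \[ \hd_\Q (\Gamma \cap N_j) \leq c-1.
  \]
\end{prop}
\begin{proof}
  We set~$\Gamma_j := \Gamma \cap N_j$ and equip~$\Gamma$ with the
  order from Proposition~\ref{prop:order}. By convexity, the
  groups~$\Gamma/\Gamma_j$ inherit bi-invariant orders. For a
  bi-ordered group~$Q$, let $\Q((Q))$ be the Malcev--Neumann division
  ring of formal series with well-ordered support. We use Neumann's
  lemma~\cite{neumann}: If $T,T' \subset Q$ are well-ordered, then so
  is~$T \cdot T'$, and each element has only finitely many
  factorisations. If $T$ consists of positive elements, then
  $\bigcup_{i \geq 0} T^i$ is well-ordered, and each element lies in
  only finitely many~$T^i$.

  \emph{Step 1: A division ring.}
  Let $R_j \subset \Q((\Gamma))$ consist of all series whose support
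  meets every coset of~$\Gamma_j$ in a finite set. Neumann's lemma,
  applied in~$\Gamma/\Gamma_j$, shows that $R_j$ is a subring and that
  summing coefficients over cosets is a ring
  homomorphism~$R_j \longrightarrow \Q((\Gamma/\Gamma_j))$. We have
  \[ \Q\Gamma \subset R_1 \subset R_2 \subset \cdots,
  \]
  and we claim that $D := \bigcup_j R_j$ is a division ring.

  Let $a \in R_j$ be non-zero and let $g$ be the least element of its
  support. The set~$\supp a \cap g\Gamma_j$ is finite. Hence, for
  large~$l \geq j$, we have~$\supp a \cap g\Gamma_l = \{g\}$. We can
  thus write $a = q \cdot g \cdot (1-b)$, where $q \in \Q^\times$ and
  where the support of~$b \in R_l$ maps to positive elements
  of~$\Gamma/\Gamma_l$. By Neumann's lemma, $\sum_{i \geq 0} b^i$ lies
  in~$R_l$. So $a$ is invertible in~$D$.

  \emph{Step 2: Ranks.}
  Let $B$ be a matrix over~$\Q\Gamma$ that has rank~$r$ over~$D$. There
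  are invertible matrices over~$D$ that transform~$B$ into a diagonal
  matrix with $r$ entries~$1$ and all other entries~$0$. For all
  large~$j$, these matrices and their inverses are defined over~$R_j$.
  Hence, the image of~$B$ over~$\Q((\Gamma/\Gamma_j))$ has rank~$r$.
  The groups~$\Gamma/\Gamma_j$ are torsion-free nilpotent
  and~$\bigcap_j \Gamma_j = \{1\}$. The two properties of the von
  Neumann rank recalled in Section~\ref{sec:kleinian} therefore
  give~$\rk^{(2)} B = r$. By~\eqref{eq:betti}, we obtain
  \[ \dim_D H_c(\Gamma;D) = b_c^{(2)}(\Gamma) = 0.
  \]

  \emph{Step 3: A splitting.}
  Let $F_*$ be a finite free resolution of~$\Q$ by left
  $\Q\Gamma$-modules. Let $P$ be the cokernel
  of~$F_{c+1} \longrightarrow F_c$ and let
  $\iota \colon P \longrightarrow F_{c-1}$ be the induced map. The
  module~$P$ is finitely presented, and it is flat
  because~$\hd_\Q\Gamma \leq c$. So $P$ is finitely generated and
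  projective. The kernel of
  \[ D \otimes_{\Q\Gamma} \iota \colon
     D \otimes_{\Q\Gamma} P \longrightarrow D \otimes_{\Q\Gamma} F_{c-1}
  \]
  is~$H_c(\Gamma;D) = 0$. Hence, this map has a $D$-linear left inverse.
  The module~$D \otimes_{\Q\Gamma} P$ is the increasing union of
  the~$R_j \otimes_{\Q\Gamma} P$, and $F_{c-1}$ has a finite basis.
  Thus, for some~$j$, the left inverse restricts to a left inverse
  of~$R_j \otimes_{\Q\Gamma} \iota$.

  \emph{Step 4: Conclusion.}
  Let $V$ be a right $\Q\Gamma_j$-module and set
  \[ V' := V \otimes_{\Q\Gamma_j} \Q\Gamma
     \quad\text{and}\quad
     V'' := V \otimes_{\Q\Gamma_j} R_j.
  \]
  Decomposing series along the cosets of~$\Gamma_j$ gives a map
  from~$V''$ to a direct product of copies of~$V$, one for each coset.
  Its composition with~$V' \longrightarrow V''$ is the inclusion of the
  direct sum. Hence, $V' \longrightarrow V''$ is injective. As $P$ is
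  flat,
  $V' \otimes_{\Q\Gamma} P \longrightarrow V'' \otimes_{\Q\Gamma} P$ is
  injective as well. By Step~3, $V'' \otimes_{\Q\Gamma} \iota$ is
  injective, and therefore so is~$V' \otimes_{\Q\Gamma} \iota$. The
  kernel of the latter map is~$H_c(\Gamma_j;V)$.

  We conclude that $H_c(\Gamma_j;V) = 0$ for all~$V$.
  Since~$\hd_\Q \Gamma_j \leq c$, this
  proves~$\hd_\Q \Gamma_j \leq c-1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cubical}}

\begin{proof}[Proof of Theorem~\ref{thm:cubical}]
  We choose a labelling of~$C_0$. By downward induction
  on~$c \in \{\half n, \dots, n\}$, we prove the following statement:
  For every~$\varepsilon > 0$ there is a local
  isometry~$C \longrightarrow C_0$ from a compact connected cube
  complex with
  \[ \df(C) \leq \varepsilon
     \quad\text{and}\quad
     \hd_\Q \pi_1(C) \leq c.
  \]
  For~$c = n$, we take~$C := C_0$.

  Suppose that the statement holds for some~$c > \half n$; then
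  $c > n/2$. Let $\varepsilon > 0$ and choose~$C$
  with~$\df(C) \leq \varepsilon/2$ such that $\Gamma := \pi_1(C)$
  satisfies~$\hd_\Q \Gamma \leq c$. The complex~$C$ is a finite
  classifying space for~$\Gamma$. Its universal covering is convex
  in~$\widetilde C_0$, so $\Gamma$ is a quasi-convex subgroup of the
  lattice~$\pi_1(C_0)$. Hence, $\Gamma$ is convex cocompact, and
  Proposition~\ref{prop:vanishing} gives~$b_c^{(2)}(\Gamma) = 0$.

  The labelling embeds~$\Gamma$ into~$A_\Sigma$. By
  Proposition~\ref{prop:drop}, there is a~$j$
  with~$\hd_\Q (\Gamma \cap N_j) \leq c-1$. We apply
  Proposition~\ref{prop:box} $j-1$~times, each time increasing the
  defect by at most~$\varepsilon/(2j)$. The result is a local
  isometry~$C' \longrightarrow C$ such that $C'$ has depth~$j$
  and~$\df(C') \leq \varepsilon$. Then $\pi_1(C')$ embeds
  into~$\Gamma \cap N_j$, and so~$\hd_\Q \pi_1(C') \leq c-1$.
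\end{proof}

\subsection{Proof of Theorem~\ref{thm:expansion}}

Let $G$ be a unimodular Lie group with finitely many components, and
let $H, \Gamma \subset G$ be discrete subgroups. We write
$Y := G/\Gamma$ and consider the Hilbert
space~$\mathcal H := L^2(Y,\nu;\ell^2 H)$. Let $\lambda$ be the left
regular representation of~$H$. Then $H$ acts unitarily
on~$\mathcal H$ by
\[ \bigl(\pi(h) F\bigr)(y) := \lambda(h) F(h^{-1} y).
\]
Let $V \subset \mathcal H$ be the $H$-submodule of all functions with
compact support.

\begin{prop}[compactly supported cycles]\label{prop:cycles}
  If~$\hd_\Q \Gamma < k$, then we have $H_k(H;V) = 0$.
\end{prop}
\begin{proof}
  Let $W$ be the space of compactly supported
  $L^2$-functions~$G \longrightarrow \ell^2 H$. The group~$H$ acts
  on~$W$ by the same formula as above, and $\Gamma$ acts by right
  translation of the argument. These two actions commute.

  We choose a proper right-invariant metric on~$G$ and a Borel
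  fundamental domain~$E$ for~$\Gamma$ that picks from each coset a
  point closest to the identity. Every compact subset of~$G$ meets only
  finitely many translates of~$E$, and every compact subset of~$Y$ has
  bounded preimage in~$E$. Hence, $W$ is the direct sum of the
  $\Gamma$-translates of the subspace of functions that vanish
  outside~$E$. So $W$ is a free $\C\Gamma$-module, and summation
  over~$\Gamma$ identifies the coinvariants~$W_\Gamma$ with the
  $H$-module~$V$. The same argument with a left-invariant metric shows
  that $W$ is a free $\C H$-module.

  Thus, both Hochschild--Serre spectral sequences
  for~$H \times \Gamma$ degenerate, and we obtain
  \[ H_k(H;V) \cong H_k(H \times \Gamma; W) \cong H_k(\Gamma;W_H) = 0.
     \qedhere
  \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:expansion}]
  We fix a finite classifying space for~$H$, with $n_k$~cells in
  dimension~$k$ and boundary matrices~$\partial_*$. Let $S \subset H$
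  be a finite symmetric set that contains the identity and the supports
  of all entries of $\partial_k$ and~$\partial_{k+1}$. We
  set~$\beta := b_k^{(2)}(H)/n_k$.

  The operators~$\pi(h)$ and the multiplication operators
  from~$L^\infty(Y)$ generate the crossed product von Neumann
  algebra~$L^\infty(Y) \rtimes H$ on~$\mathcal H$. It carries the usual
  faithful normal semi-finite trace~$\tau$, which we extend to matrices
  by summing over the diagonal. Moreover, $\pi$ extends to a normal
  embedding of the group von Neumann algebra of~$H$. For a compact
  set~$A \subset Y$, let $p_A$ be the projection given by
  multiplication with the characteristic function of~$A$. If $x$ is a
  square matrix over the group von Neumann algebra, then
  \begin{equation}\label{eq:trace}
    \tau\bigl(p_A \cdot \pi(x) \cdot p_A\bigr)
    = \nu(A) \cdot \operatorname{tr}_H(x).
  \end{equation}

  Let $B$ be one of the matrices $\partial_k$ and~$\partial_{k+1}^*$.
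  Let $z_B$ be the projection
  onto~$p_A \mathcal H^{n_k} \cap \ker \pi(B)$, and let $e_B$ be the
  projection onto the closure of the image of~$\pi(B) \cdot p_A$. By
  polar decomposition,
  \[ \tau(z_B) + \tau(e_B) = n_k \cdot \nu(A).
  \]
  The projection~$e_B$ lies below~$p_{S \cdot A}$ and below the range
  projection of~$\pi(B)$. Hence, \eqref{eq:trace}
  gives~$\tau(e_B) \leq \nu(S \cdot A) \cdot \rk^{(2)} B$, and so
  \[ \tau(z_B) \geq n_k \cdot \nu(A) - \nu(S \cdot A) \cdot \rk^{(2)} B.
  \]

  The elements in the image of~$z_{\partial_k}$ are cycles with
  coefficients in~$V$. By Proposition~\ref{prop:cycles}, they lie in
  the image of~$\pi(\partial_{k+1})$, and thus they are orthogonal
  to~$\ker \pi(\partial_{k+1}^*)$. So $z_{\partial_k}$
  and~$z_{\partial_{k+1}^*}$ are orthogonal subprojections of~$p_A$,
  and their traces add up to at most~$n_k \cdot \nu(A)$. Together
  with~\eqref{eq:betti}, this yields
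  \[ n_k \cdot \nu(A)
     \leq \bigl(\rk^{(2)} \partial_k + \rk^{(2)} \partial_{k+1}\bigr)
          \cdot \nu(S \cdot A)
     = \bigl(n_k - b_k^{(2)}(H)\bigr) \cdot \nu(S \cdot A).
  \]
  Therefore,
  $\nu(S \cdot A \setminus A) \geq \beta \cdot \nu(S \cdot A)
  \geq \beta \cdot \nu(A)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsec:proofmain}

It remains to relate expansion and defect to the bottom of the
spectrum. Both translations are standard.

\begin{prop}[lower bound for~$\lambda_0$]\label{prop:lower}
  Let $n_1, \dots, n_r \geq 2$, let $X := \prod_i \Hyp^{n_i}$, and let
  $G := \prod_i \Isom(\Hyp^{n_i})$. There is a~$\kappa > 0$ such
  that~$\lambda_0(\Gamma \backslash X) \geq \kappa$ holds for all
  torsion-free discrete subgroups~$\Gamma \subset G$
  with~$\hd_\Q \Gamma < \sum_i \half{n_i}$.
\end{prop}
\begin{proof}
  For each~$i$, we choose a torsion-free cocompact lattice
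  of~$\Isom(\Hyp^{2\half{n_i}})$, viewed as a subgroup
  of~$\Isom(\Hyp^{n_i})$. Let $H \subset G$ be their product and
  let~$k := \sum_i \half{n_i}$. The K\"unneth formula
  gives~$b_k^{(2)}(H) > 0$. Let $S$ and~$\beta$ be as in
  Theorem~\ref{thm:expansion}.

  Let $K \subset G$ be the stabiliser of a point~$o \in X$. We identify
  the quotient manifold with~$K \backslash G/\Gamma$ and normalise
  $\nu$ so that it pushes forward to the Riemannian volume. Let $f$ be
  a non-zero compactly supported smooth function on this manifold, and
  let $F$ be its lift to~$G/\Gamma$. Applying
  Theorem~\ref{thm:expansion} to the compact
  sets~$\{F^2 \geq t\}$ and integrating over~$t > 0$ gives
  \[ \beta \cdot \|F\|_2^2
     \leq \sum_{s \in S} \bigl\|(sF)^2 - F^2\bigr\|_1
     \leq 2 \cdot \|F\|_2 \cdot \sum_{s \in S} \|sF - F\|_2.
  \]
  By the Cartan decomposition, $s^{-1} \in K \cdot \exp(Z)$, where the
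  curves~$t \longmapsto K \exp(tZ) g$ on~$[0,1]$ are geodesics of
  length~$d(o,so)$ for all~$g \in G$. Integrating along these curves
  and using the invariance of~$\nu$, we
  find~$\|sF - F\|_2 \leq d(o,so) \cdot \|\nabla f\|_2$. Hence, we can
  take
  \[ \kappa := \biggl(\frac{\beta}{2 \cdot \sum_{s \in S} d(o,so)}\biggr)^2.
     \qedhere
  \]
\end{proof}

\begin{prop}[upper bound for~$\lambda_0$]\label{prop:upper}
  Let $C_0$ be as in Theorem~\ref{thm:cubical}. There is a
  constant~$L$ such that every local isometry~$C \longrightarrow C_0$
  from a compact connected cube complex satisfies
  \[ \lambda_0\bigl(\pi_1(C) \backslash \Hyp^n\bigr) \leq L \cdot \df(C).
  \]
\end{prop}
\begin{proof}
  We choose a $\pi_1(C_0)$-equivariant smooth partition of
  unity~$(\varphi_x)_x$ on~$\Hyp^n$ that is indexed by the vertices
  of~$\widetilde C_0$ and consists of non-zero compactly supported
  functions. There is an~$R$ such that the supports of $\varphi_x$
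  and~$\varphi_y$ can only meet if $x$ and~$y$ are at combinatorial
  distance at most~$R$. All constants below depend only on $C_0$ and on
  this choice.

  We view $\widetilde C$ as a subcomplex of~$\widetilde C_0$. The sum
  of the~$\varphi_x$ over all vertices~$x$ of~$\widetilde C$ descends
  to a compactly supported
  function~$f \colon \pi_1(C) \backslash \Hyp^n \longrightarrow [0,1]$.
  Its gradient is uniformly bounded, and $\|f\|_2^2$ is at least a
  positive constant times~$|C^{(0)}|$.

  If no vertex within distance~$R$ of~$x$ in~$\widetilde C$ is
  deficient, then $\widetilde C$ contains all vertices of the $R$-ball
  around~$x$ in~$\widetilde C_0$. In this case, $f$ takes its maximal
  value~$1$ on the support of~$\varphi_x$, and so $\nabla f$ vanishes
  there. The number of $\pi_1(C)$-orbits of the remaining vertices
  of~$\widetilde C$ is at most a constant
  times~$\df(C) \cdot |C^{(0)}|$. Hence, the same kind of bound holds
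  for~$\|\nabla f\|_2^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  The second part follows from Proposition~\ref{prop:lower}
  with~$r = 1$ and formula~\eqref{eq:eps}.

  For the first part, we pass to a finite index subgroup of the given
  lattice that is the fundamental group of a compact special cube
  complex~$C_0$. Theorem~\ref{thm:cubical} provides local
  isometries~$C_i \longrightarrow C_0$ with~$\df(C_i) \rightarrow 0$
  such that the groups~$\Gamma_i := \pi_1(C_i)$
  satisfy~$\hd_\Q \Gamma_i \leq \half n$. These groups are torsion-free
  and convex cocompact. By Proposition~\ref{prop:upper}
  and~\eqref{eq:eps}, we have~$\delta(\Gamma_i) \rightarrow n-1$. The
  second part then forces~$\hd_\Q \Gamma_i = \half n$ for all
  large~$i$, and we discard the other terms. Finally,
  $\cd_\Q \Gamma_i = \hd_\Q \Gamma_i$, because $C_i$ is a finite
  classifying space.
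\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:products}]
  If~$d < \sum_i \half{n_i}$, then the infimum is positive by
  Proposition~\ref{prop:lower}. Otherwise, we take products of the
  groups from Theorem~\ref{thm:main}~(1), one in each factor.
  Homological dimension is subadditive under products, and $\lambda_0$
  is additive under Riemannian products. By~\eqref{eq:eps}, the infimum
  is zero.
\end{proof}

\end{document}
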